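\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Embedded hypersurfaces of constant mean curvature]{Embedded hypersurfaces of constant mean curvature in closed Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study min-max hypersurfaces of constant mean curvature $c>0$ in a closed Riemannian manifold of dimension $3\le n\le 7$. For a general metric they are only known to be almost embedded. We prove that the min-max value is attained either by an embedded hypersurface of index one or by a degenerate stable one. As a consequence, every such manifold contains a closed embedded hypersurface of constant mean curvature $c$ for all but finitely many $c>0$. For an open and dense set of metrics it contains one for every $c>0$.
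\end{abstract}

\maketitle

\section{Introduction}

This article concerns closed hypersurfaces with a given constant mean curvature $c>0$ in a closed, connected, smooth Riemannian manifold $(M,g)$ of dimension $n$. The boundary of a smooth set $E\subset M$ is such a hypersurface exactly when $E$ is a critical point of the energy
\begin{equation}\label{energy}
\A(E)=P(E)-c|E|,
\end{equation}
where $P(E)$ is the perimeter and $|E|$ the volume. Both $\emptyset$ and $M$ are strict local minimizers of \eqref{energy}, and the height $L$ of the mountain pass between them is called the \emph{width}. Zhou and Zhu \cite{ZZ1,ZZ2} proved that for $3\le n\le7$ the width is attained by a set whose boundary is a smooth immersed hypersurface of mean curvature $c$. Another existence proof, based on the Allen--Cahn equation, is due to Bellettini and Wickramasekera \cite{BWi}. In contrast to the minimal case $c=0$, these hypersurfaces are only \emph{almost embedded}. The maximum principle allows two sheets to touch in the way two tangent balls do.

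It is thus a basic problem whether $M$ contains an \emph{embedded} closed hypersurface of mean curvature $c$. For large $c$ one finds small spheres by perturbation \cite{Ye,PX}. For a fixed $c$, White's transversality theorem \cite{Wh} excludes touching for a generic set of metrics, which depends on $c$. The result closest to ours is by Bellettini and Workman \cite{BWo}, who prove that the Allen--Cahn min-max hypersurface is embedded when $M$ has positive Ricci curvature. To our knowledge, the problem has remained open for a general metric. Our main theorem, which needs no assumption on the metric, shows that the only possible obstruction is a degenerate stable hypersurface. The terminology is explained in Section \ref{sec:prelim}.

\begin{theorem}\label{thm1}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $3\le n\le7$ and let $c>0$. There is a critical set $\Omega$ with $\A(\Omega)=L$ such that either
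\begin{itemize}
\item[(a)] $\pa\Omega$ is a smooth embedded hypersurface of Morse index one, or
\item[(b)] $\Omega$ is degenerate stable, i.e., the lowest eigenvalue of its Jacobi operator is zero.
\end{itemize}
\end{theorem}

Stable hypersurfaces which touch themselves turn out to be isolated, even when $c$ is allowed to vary. This leads to the following existence result. Let us call $c>0$ \emph{exceptional} if $(M,g)$ contains no smooth closed embedded hypersurface of constant mean curvature $c$.

\begin{theorem}\label{thm2}
Let $M$ be a closed connected manifold of dimension $3\le n\le 7$.
\begin{itemize}
\item[(i)] For every smooth metric on $M$ there are at most finitely many exceptional values, and each of them satisfies $c^2\le-(n-1)\min_{|v|=1}\Ric(v,v)$.
\item[(ii)] For an open and dense set of smooth metrics there are no exceptional values.
\item[(iii)] For every smooth metric, alternative \textup{(a)} of Theorem \ref{thm1} holds for all $c$ outside a relatively closed subset of $(0,\infty)$ of measure zero.
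\end{itemize}
\end{theorem}

We do not know whether the finite set in (i) can be non-empty, and our method does not decide this.

We close the introduction by describing the proof of Theorem \ref{thm1}. The starting point is the work of Julin and Niinikoski \cite{JN}, preceded by \cite{FJM} in the plane. They show that two tangent balls in $\R^n$, although critical for \eqref{energy}, are not stationary for its gradient flow. The reason is that a thin neck between the balls lowers the energy, and a time-discrete comparison argument then forces the neck to grow. We insert the same neck at a touching point of the min-max set $\Omega$. If $\Omega$ is unstable, this gives a second direction of descent, so one can pass from subsets of $\Omega$ to supersets of $\Omega$ below the level $L$. A detour of this kind is also the basis of \cite{BWo}, and the cut-off which makes the two directions independent is familiar from \cite{KMN}.

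The main issue is to continue the detour on both sides. Positive Ricci curvature allows one to use parallel hypersurfaces. We use monotone time-discrete flows instead, but these may stop at stable sets, which may themselves have touching points. The new point is a choice of the min-max sequence which places $\Omega$ between two consecutive stable barriers that cannot be joined below the level $L$, and which forces the discrete flows to reach these barriers. The reduction to a region without stable hypersurfaces is inspired by \cite{MR,So}, and the use of nested families by \cite{CL,CLS}.

\section{Notation and preliminary results}\label{sec:prelim}

We always assume $3\le n\le7$. Sets of finite perimeter which differ by a null set are identified, and convergence and continuity of sets refer to the distance $|E\Delta F|$. The reduced boundary of $E$ is $\pa^*E$, and $P(E;V)=\Ha^{n-1}(\pa^*E\cap V)$. For $E\subset F$ we denote by $[E,F]$ the family of sets $G$ of finite perimeter with $E\subset G\subset F$. The energy $\A$ is lower semicontinuous, its sublevel sets are compact, and
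\begin{equation}\label{submod}
\A(E\cap F)+\A(E\cup F)\le\A(E)+\A(F).
\end{equation}
We refer to \cite{Ma} for these facts. By the isoperimetric inequality,
\begin{equation}\label{isop}
\A(E)\ge C^{-1}|E|^{\frac{n-1}{n}}\qquad\text{when $|E|$ is small.}
\end{equation}

A \emph{chain} from $E$ to $F$ is a finite sequence $E=E_0,\dots,E_m=F$ of sets of finite perimeter. It is an \emph{$\eps$-chain} if $|E_i\Delta E_{i-1}|\le\eps$ for all $i$, and a \emph{strong $\eps$-chain} if $\|\chi_{E_i}-\chi_{E_{i-1}}\|_{BV(M)}\le\eps$ for all $i$. We say that $E$ and $F$ are \emph{joined at level $\ell$} if for every $\eps>0$ there is an $\eps$-chain from $E$ to $F$ in $\{\A\le\ell\}$. The width is
\[
L=\inf\{\ell:\ \emptyset\text{ and }M\text{ are joined at level }\ell\}.
\]
It follows from \eqref{isop} that $L>0=\max\{\A(\emptyset),\A(M)\}$.

The first lemma shows that strong chains give the same width, so that $L$ is the min-max value of \cite{ZZ1}. It is a variant of the interpolation lemmas of min-max theory \cite{Pi,ZZ1}.

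\begin{lemma}\label{interpol}
There is $C_1=C_1(M,g)$ such that for all sets $E,F$ of finite perimeter and every $\eps>0$ there is a strong $\eps$-chain from $E$ to $F$ in $[E\cap F,E\cup F]$ on which
\[
\A\le\max\{\A(E),\A(F)\}+C_1|E\Delta F|^{\frac{n-1}{n}}.
\]
\end{lemma}

\begin{proof}
Fix a small $r_0=r_0(M,g)$. Given $r\le r_0$, let $\{x_j\}$ be a maximal $r$-separated subset of $M$. By the coarea formula we find balls $B_j=B(x_j,\rho_j)$, with $r<\rho_j<2r$, such that $Y=\bigcup_j\pa B_j$ meets $\pa^*E\cup\pa^*F$ in an $\Ha^{n-1}$-null set and
\[
\Ha^{n-1}(Y\cap(E\Delta F))\le C|E\Delta F|/r .
\]
Here $E\Delta F$ is represented by its points of density one. The cells $V_j=B_j\setminus\bigcup_{i<j}B_i$ form a partition of $M$. We relabel them so that the numbers
\[
a_j=P(F;V_j)-c|F\cap V_j|-P(E;V_j)+c|E\cap V_j|
\]
are non-decreasing. Then their partial sums are at most $\max\{0,\A(F)-\A(E)\}$. Let $G_i$ agree with $F$ in the first $i$ cells and with $E$ elsewhere. This is a chain from $E$ to $F$ in $[E\cap F,E\cup F]$ with
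\[
\A(G_i)\le\max\{\A(E),\A(F)\}+C|E\Delta F|/r ,
\]
and consecutive members differ only in a ball of radius $2r$.

We apply this construction first with $r_1=r_0(|E\Delta F|/|M|)^{1/n}$, then to each pair of consecutive members with $r_2=r_1/2$, and so on. The $k$th stage raises the maximal energy by at most $Cr_k^{n-1}$, and summing over $k$ gives the energy bound. Two consecutive members of the $k$th chain differ only in a ball $B$ of radius $2r_k$. Up to null sets, their reduced boundaries lie in $\pa^*E\cup\pa^*F\cup Y_1\cup\dots\cup Y_k$, where $Y_l$ is the union of spheres used at stage $l$ in their construction. Since $\bar B$ meets a bounded number of the spheres in each $Y_l$, the $BV$-distance of the two members is at most
\[
2P(E;\bar B)+2P(F;\bar B)+Ckr_k^{n-1}.
\]
This tends to zero uniformly as $k\to\infty$, because perimeter measures have no atoms.
\end{proof}

An \emph{increasing path} is a continuous family of sets $(E_t)$, defined on a compact interval, with $E_s\subset E_t$ for $s\le t$. The next lemma is close to a result of Chambers and Liokumovich \cite{CL}. We prove it with an argument of Bienstock and Seymour from graph theory \cite{BS}.

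\begin{lemma}\label{nested}
Let $E\subset F$ and assume that for every $\eps>0$ there is an $\eps$-chain from $E$ to $F$ in $[E,F]\cap\{\A\le\ell+\eps\}$. Then there is an increasing path from $E$ to $F$ in $\{\A\le\ell\}$.
\end{lemma}

\begin{proof}
Fix $\eps$ and consider the chains $E=X_0,\dots,X_m=F$ in $[E,F]\cap\{\A\le\ell+\eps\}$ with $|X_i\setminus X_{i-1}|\le\eps$ for all $i$. For a suitable fixed $m$ they form a non-empty compact family. Among the minimizers of $\sum_i\A(X_i)$ we choose one which minimizes $\sum_i|X_i|$.

Let $2\le i\le m-1$. We have $\A(X_{i-1}\cup X_i)\ge\A(X_i)$, since otherwise we could replace $X_i$ by $X_{i-1}\cup X_i$. Hence $\A(X_{i-1}\cap X_i)\le\A(X_{i-1})$ by \eqref{submod}. We may therefore replace $X_{i-1}$ by $X_{i-1}\cap X_i$, and the second minimality gives $X_{i-1}\subset X_i$. For $i=1$ and $i=m$ this inclusion is trivial.

For $|E|\le v\le|F|$ let $E^\eps_v$ be the first member with volume at least $v$. These sets increase with $v$ and $|E^\eps_v\Delta E^\eps_{v'}|\le|v-v'|+\eps$. By compactness and a diagonal argument they converge to the desired path along a sequence $\eps\to0$.
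\end{proof}

We will use two relations between sets:
\begin{align*}
E\preceq F\quad&\text{if there is an increasing path from $E$ to $F$ in }\{\A\le L\},\\
E\sim F\quad&\text{if $E$ and $F$ are joined at some level }\ell<L .
\end{align*}
The first one is transitive. It is also closed under convergence, as one sees by parametrizing the paths by volume and using the Arzel\`a--Ascoli theorem. The second one is an equivalence relation on $\{\A<L\}$. Lemma \ref{nested} and the definition of $L$ give
\begin{equation}\label{start}
\emptyset\preceq M\qquad\text{and}\qquad\emptyset\not\sim M .
\end{equation}

Next we define the almost embedded boundaries of \cite{ZZ1}. The mean curvature is the sum of the principal curvatures, and it is positive for small balls.

\begin{definition}\label{critdef}
An open set $\Omega\ne\emptyset,M$ is \emph{critical} if $\pa\Omega$ is the image of a closed immersed hypersurface $\Sigma$, with unit normal $\nu$ and mean curvature $c$, and at each $p\in\pa\Omega$ one of the following holds.
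\begin{itemize}
\item[(i)] One sheet passes through $p$, and near $p$ the set $\Omega$ is a smooth domain with outer normal $\nu$.
\item[(ii)] Two sheets pass through $p$, and in suitable coordinates $(x',x_n)$ centered at $p$
\[
\Omega=\{x_n<u_1(x')\}\cup\{x_n>u_2(x')\},\qquad u_1\le u_2,\quad u_1(0)=u_2(0)=0,
\]
where the sheets are the graphs of $u_1$ and $u_2$, with $\nu$ pointing up and down respectively. We then call $p$ a \emph{touching point}.
\end{itemize}
\end{definition}

No other kind of touching is possible for an almost embedded boundary, since by the maximum principle two sheets which enclose a layer of $\Omega$ cannot meet. As $c>0$, the Hessian of $u_2-u_1$ is non-zero at every touching point. Hence the touching points form a closed $\Ha^{n-1}$-null set. By a \emph{component} we mean a connected component of the manifold $\Sigma$.

The Jacobi operator on $\Sigma$ and its quadratic form are
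\[
J=-\Delta_\Sigma-|\mathrm{II}|^2-\Ric(\nu,\nu),\qquad Q(\psi)=\int_\Sigma\psi J\psi ,
\]
where $\mathrm{II}$ is the second fundamental form. No volume constraint is imposed on $\psi$. The \emph{index} is the number of negative eigenvalues of $J$. We call $\Omega$, or one of its components, \emph{stable}, \emph{strictly stable} or \emph{degenerate stable} if the lowest eigenvalue is non-negative, positive or zero, respectively.

It is convenient to separate the sheets at the touching points. The completion $\hat\Omega$ of $\Omega$ in its length metric is a compact manifold with smooth boundary $\Sigma$. Attaching a thin outer collar, we get an open manifold $N_\Omega$ and a local isometry $\pi:N_\Omega\to M$, which is the identity on $\Omega$ and the normal exponential map near $\Sigma$. A subset of $\Omega$ has the same perimeter in $M$ and in $N_\Omega$, since the touching points are negligible. For a small smooth function $w$ on $\Sigma$, let $D_w\subset N_\Omega$ be the open domain bounded by the normal graph of $w$, and put
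\[
\Omega_w=\pi(D_w),\qquad m_w(y)=\#\big(\pi^{-1}(y)\cap D_w\big).
\]
The divergence theorem in $D_w$ shows that the total variation of $m_w$ is at most $P(D_w)$. Therefore $\sum_{k\ge1}\A(\{m_w\ge k\})\le\A(D_w)$ by the coarea formula. For small $w$ the terms with $k\ge2$ are non-negative by \eqref{isop}. The second variation formula in $N_\Omega$ then yields, for every $\psi\in C^\infty(\Sigma)$,
\begin{equation}\label{secondvar}
\A(\Omega_{t\psi})\le\A(D_{t\psi})=\A(\Omega)+\frac{t^2}{2}Q(\psi)+o(t^2).
\end{equation}

\begin{remark}\label{common}
Let $\Omega\subset\Omega'$ be critical sets with boundaries $\Sigma$ and $\Sigma'$. The inclusion extends to a local isometry $\hat\Omega\to\hat\Omega'$. By the strong maximum principle, a component of $\Sigma$ is either mapped into the interior $\Omega'$ or covers a component of $\Sigma'$. In the latter case the covering is injective almost everywhere, hence a diffeomorphism, and we call the component \emph{common}. Consequently, if $\psi\ge0$ on $\Sigma$ and $\psi'\ge0$ on $\Sigma'$ vanish on the common components, then $\Omega_{t\psi}$ and $\Omega'_{-t\psi'}$ belong to $[\Omega,\Omega']$ for small $t\ge0$.
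\end{remark}

We need two results of Zhou and Zhu. The first is their min-max theorem \cite{ZZ1,ZZ2}. See also \cite[Theorem 1.7]{Zh} for the formulation in terms of a given optimal sequence.

\begin{theorem}\label{minmax}
Let $\Phi_j$ be strong $\eps_j$-chains from $\emptyset$ to $M$ such that $\eps_j\to0$ and $\max_{\Phi_j}\A\to L$. Then, along a subsequence, there are members $E_j$ of $\Phi_j$ which converge to a critical set $\Omega$ with $\A(\Omega)=L$.
\end{theorem}

The second is the compactness theorem for stable hypersurfaces \cite[Section 2]{ZZ1}. It is stated there for a fixed metric. It rests on a curvature estimate which is obtained by blow-up from \cite{SS}, and which is therefore uniform along a smoothly converging sequence of metrics.

\begin{theorem}\label{compact}
Let $g_j\to g$ smoothly and $0<c_j\to c$, and let $\Omega_j$ be stable critical sets for $(g_j,c_j)$ with boundaries $\Sigma_j$ of uniformly bounded area. Along a subsequence the following holds.
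\begin{itemize}
\item[(i)] If $c>0$, then $\Omega_j$ converge to a stable critical set $\Omega$ for $(g,c)$, and $\Sigma_j$ is the normal graph over $\Sigma$ of a function $w_j$, where $w_j\to0$ smoothly.
\item[(ii)] If $c=0$, then $\Sigma_j$ converge locally smoothly, possibly with several sheets, to a closed embedded minimal hypersurface.
\end{itemize}
\end{theorem}

In case (i) the integer valued functions $m_{w_j}$ and $\chi_{\Omega_j}$ have the same distributional gradient and are close in $L^1$. They are thus equal for large $j$, which means that
\begin{equation}\label{injective}
\pi\ \text{ is injective on }D_{w_j}.
\end{equation}

\section{Stable critical sets and exceptional values}

We first show that critical sets act as barriers for local minimization. In the next lemma it is convenient to count $\emptyset$ and $M$ as stable critical sets with empty boundary.

\begin{lemma}\label{obstacle}
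Let $\Omega_1\subset\Omega_2$ be critical sets, at least one of which is stable. Let $T\in[\Omega_1,\Omega_2]$ and assume that $\A(T)\le\A(G)$ for all $G\in[\Omega_1,\Omega_2]$ with $|G\Delta T|$ small enough. Then $T$ is a stable critical set.
\end{lemma}

\begin{proof}
We work in $N=N_{\Omega_2}$, where $N=M$ if $\Omega_2=M$. Extend the normal of $\Omega_i$ to a smooth compactly supported vector field on $N_{\Omega_i}$ of length at most one. The divergence theorem gives a constant $\Lambda$ such that for every relatively compact $G\subset N$ of finite perimeter
\[
P(\Omega_2)\le P(G\cup\Omega_2)+\Lambda|G\setminus\Omega_2|,\qquad
P(\Omega_1)\le P(G\cap\Omega_1)+\Lambda|\Omega_1\setminus G| .
\]
For the second inequality we regard $G\cap\Omega_1$ as a subset of $N_{\Omega_1}$. By the submodularity of the perimeter, $G'=(G\cap\Omega_2)\cup\Omega_1$ satisfies $P(G')\le P(G)+2\Lambda|G\Delta T|$. If $G\Delta T$ lies in a small ball, then $G'$ is an admissible competitor, and so
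\[
P(T)\le P(G)+(2\Lambda+c)|G\Delta T| .
\]
Thus $T$ is an almost minimizer of the perimeter in $N$. Since $n\le7$, its boundary is an embedded $C^{1,\alpha}$-hypersurface in $N$, see \cite{Ta} and \cite[Theorems 26.5 and 28.1]{Ma}. It has bounded distributional mean curvature and is therefore locally a $W^{2,2}$-graph.

Away from the boundaries of the obstacles the mean curvature of $\pa T$ equals $c$. Where $\pa T$ meets a sheet of $\pa\Omega_1$ or $\pa\Omega_2$, the two have the same outer normal, and the second derivatives of their graph functions agree almost everywhere on the contact set. Hence the mean curvature equals $c$ almost everywhere, and $\pa T$ is smooth. By the strong maximum principle each component of $\pa T$ either lies in $\Omega_2$ or is a component of $\pa\hat\Omega_2$. It follows that $T$ is a critical set in $M$.

Suppose that a component of $\pa T$ is unstable, and let $\varphi>0$ be its first eigenfunction, extended by zero. This component is not common with the stable obstacle. By Remark \ref{common}, either $T_{t\varphi}$ or $T_{-t\varphi}$ belongs to $[\Omega_1,\Omega_2]$ for all small $t>0$. In view of \eqref{secondvar}, this contradicts the minimality of $T$.
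\end{proof}

A strictly stable set with a touching point is not a local minimizer, because one may add a neck. It is, however, a strict local minimizer among its own subsets.

\begin{lemma}\label{strict}
Let $\Omega$ be a strictly stable critical set. Then $\A(F)>\A(\Omega)$ for all $F\subset\Omega$ such that $|\Omega\setminus F|$ is positive and small enough.
\end{lemma}

\begin{proof}
Let $\varphi>0$ be a first eigenfunction on each component, so that $J\varphi>0$. For small $t_0$ the hypersurfaces $\pa D_{-t\varphi}$, $0\le t\le2t_0$, foliate a collar in $\hat\Omega$. Their mean curvatures satisfy $0<H_t\le c-at$ with some $a>0$. Denote their outer normals by $\nu_t$ and set $X=\zeta(t)\nu_t$, extended by zero. Here $\zeta$ is smooth and non-increasing, equals $1-\kappa t^2$ on $[0,t_0]$ and vanishes near $2t_0$. If $\kappa>0$ is small, then
\[
\Div X\le c-at+C\kappa t<c\qquad\text{for }0<t\le t_0 .
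\]
In $D=D_{-t_0\varphi}$ we have $|X|\le1-\kappa t_0^2$. Writing $G=\Omega\setminus F$ and applying the divergence theorem to $\Omega$ and to $F$, we obtain
\[
\A(F)-\A(\Omega)\ge\kappa t_0^2P(G;D)-C|G\cap D|+\int_{G\setminus D}(c-\Div X).
\]
When $|G|$ is small, the relative isoperimetric inequality gives $P(G;D)\ge C^{-1}|G\cap D|^{\frac{n-1}{n}}$, and the right-hand side is positive.
\end{proof}

Next we describe the hypersurfaces of constant mean curvature near a stable one. Normal graphs are always taken with respect to $g$.

\begin{lemma}\label{curve}
Let $\Gamma$ be a closed connected immersed hypersurface in $(M,g)$ with a unit normal. Assume that it has constant, possibly zero, mean curvature and that it is stable, with first eigenfunction $\varphi>0$. For every metric $g'$ near $g$, the functions $w$ near zero in $C^{2,\alpha}(\Gamma)$ whose graphs have constant mean curvature with respect to $g'$ form a smooth curve $(w_t)$. It is parametrized by $t=\int_\Gamma w_t\varphi$ and satisfies $\pa_tw_t>0$.
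\end{lemma}

\begin{proof}
Let $J\varphi=\lambda\varphi$, and let $H_{g'}(w)$ be the mean curvature of the graph of $w$. At $g'=g$ and $w=0$, the map $(w,\gamma)\mapsto(H_{g'}(w)-\gamma,\int w\varphi)$ from $C^{2,\alpha}\times\R$ to $C^{0,\alpha}\times\R$ has the differential
\[
(w,\gamma)\mapsto\Big(Jw-\gamma,\ \int_\Gamma w\varphi\Big),
\]
which is Fredholm of index zero. An element of its kernel satisfies $\gamma\int\varphi=\lambda\int w\varphi=0$. Then $Jw=0$ and $w\perp\varphi$, so $w=0$ because the second eigenvalue is positive. The implicit function theorem gives the curve $(w_t,\gamma(t))$.

For $g'=g$ and $t=0$ its derivative satisfies $J\dot w=\dot\gamma$ and $\int\dot w\varphi=1$, whence $\dot\gamma\int\varphi=\lambda$. If $\lambda=0$, then $\dot w$ is a positive multiple of $\varphi$. If $\lambda>0$, then $J\dot w>0$, and $\dot w>0$ by the maximum principle. The positivity persists for nearby $g'$ and $t$.
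\end{proof}

Let us fix a metric $g$. Lemma \ref{interpol} gives $L\le C_1|M|^{\frac{n-1}{n}}$ for every $c$. If a stable critical set exists, then $Q(1)\ge0$ and $|\mathrm{II}|^2\ge c^2/(n-1)$ imply
\begin{equation}\label{ricci}
c^2\le-(n-1)\min_{|v|=1}\Ric(v,v).
\end{equation}
These bounds are locally uniform in the metric. Hence there is $K$ such that, for all metrics near $g$ and all $c>0$, every stable critical set whose energy equals the width satisfies
\begin{equation}\label{K}
c\le K\qquad\text{and}\qquad P(\Omega)\le K .
\end{equation}
We call a hypersurface \emph{pinched} for a metric $g'$ if it is a non-embedded component of a stable critical set for $(g',c)$ which satisfies \eqref{K}. The value $c>0$ is not fixed here.

\begin{lemma}\label{pinched}
Let $g_j\to g_\infty$ smoothly and let $\Gamma_j$ be pinched for $g_j$. Then a subsequence of $\Gamma_j$ converges smoothly to a hypersurface $\Gamma$ which is pinched for $g_\infty$. If in addition $\Gamma$ has constant mean curvature with respect to every $g_j$, then $\Gamma_j=\Gamma$ for all large $j$ in this subsequence.
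\end{lemma}

\begin{proof}
Let $\Omega_j$ and $c_j$ be the associated sets and constants. We may assume that $c_j\to c$ and that the conclusion of Theorem \ref{compact} holds.

Suppose first that $c=0$. Then $\Gamma_j$ converge to a connected embedded minimal hypersurface $\Gamma_0$. Assign to a point of $\Gamma_j$ its nearest point $x\in\Gamma_0$ and the unit normal at $x$ which is close to the normal of $\Gamma_j$. This defines a covering of a component $\Gamma'$ of the unit normal bundle of $\Gamma_0$. The points of a fiber have different heights, since at a touching point the two normals are opposite. The highest points thus form a continuous section, and the covering has degree one. So $\Gamma_j$ is the graph over $\Gamma'$ of a function which tends smoothly to zero, and in particular $\Gamma'$ is stable.

If $\Gamma_0$ is two-sided, this graph is embedded. Otherwise $\Gamma'$ is a double cover of $\Gamma_0$ with deck transformation $\tau$, and $\Gamma_j$ is the graph of $w_{t_j}$, where $(w_t)$ is the curve of Lemma \ref{curve} for $\Gamma'$ and $g_j$. The graph of $-w\circ\tau$ is the graph of $w$ with the opposite normal, and $\varphi\circ\tau=\varphi$. By uniqueness, $w_{-t}=-w_t\circ\tau$ and the mean curvature is an odd function of $t$. Since $c_j>0$, we have $t_j\ne0$. Then $w_{t_j}+w_{t_j}\circ\tau=w_{t_j}-w_{-t_j}$ has no zeros, which means that $\Gamma_j$ is embedded. Both cases are contradictory, and therefore $c>0$.

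Now $\Omega_j$ converge to a stable critical set $\Omega$ which satisfies \eqref{K}. Along a subsequence, $\Gamma_j$ are graphs over one component $\Gamma$ of $\Sigma$. This component is not embedded, since otherwise $\Gamma_j$ would be. This proves the first claim.

For the second claim we write $\Gamma_j$ as the graph of $w_{t_j}$, now using the curve for $\Gamma$ and $g_j$. By the additional assumption $w_0=0$, so $w_{t_j}$ has the sign of $t_j$. If $t_j<0$, then the graph lies in $\Omega\subset N_\Omega$, where $\pi$ is injective, and $\Gamma_j$ is embedded. If $t_j>0$, then $\Gamma$ lies in the domain in \eqref{injective}, and $\Gamma$ is embedded. Hence $t_j=0$.
\end{proof}

We are ready to deduce the existence result from Theorem \ref{thm1}.

\begin{proof}[Proof of Theorem \ref{thm2}]
If $c$ is exceptional, then alternative (b) of Theorem \ref{thm1} holds and no component of $\Omega$ is embedded. Thus \eqref{ricci} holds, and there is a degenerate stable pinched hypersurface with mean curvature $c$. Lemma \ref{pinched} with $g_j=g$ shows that only finitely many hypersurfaces $\Gamma^1,\dots,\Gamma^m$ are pinched for $g$. This proves (i).

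By unique continuation, distinct $\Gamma^i$ have no open piece in common. We may therefore choose points $p_i\in\Gamma^i$ near which $\bigcup_k\Gamma^k$ is a single embedded sheet. Let $\zeta_i\ge0$ be cut-off functions with small supports and $\zeta_i(p_i)=1$, and define
\[
f=\sum_i\zeta_i\dist(\cdot,\Gamma^i)^2,\qquad g_s=e^{2sf}g .
\]
Both $f$ and $\nabla f$ vanish on every $\Gamma^i$. Hence $\Gamma^i$ has the same constant mean curvature with respect to $g_s$, while its Jacobi operator becomes $J+(n-1)s\nabla^2f(\nu,\nu)$. The added potential is non-negative and not identically zero for $s>0$, so $\Gamma^i$ is strictly stable for $g_s$.

By Lemma \ref{pinched}, for small $s>0$ every hypersurface which is pinched for $g_s$ is one of the $\Gamma^i$. Fix such an $s$. By the first claim of the same lemma, for all metrics near $g_s$ every pinched hypersurface is strictly stable. These metrics have no exceptional values. Since $g$ was arbitrary, (ii) follows.

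Finally, let $\mathcal N$ be the set of $c>0$ for which $g$ admits a degenerate stable critical set satisfying \eqref{K}. Alternative (a) holds for $c\notin\mathcal N$, and $\mathcal N$ is relatively closed by Theorem \ref{compact}. The same theorem shows that, for each $\delta>0$, finitely many of the curves in Lemma \ref{curve} contain all components of the stable critical sets which satisfy \eqref{K} and $c\ge\delta$. Along such a curve the Jacobi operator maps the normal velocity to the constant $\gamma'(t)$. At a degenerate stable member we integrate this identity against the positive element of the kernel and get $\gamma'(t)=0$. Sard's theorem then yields (iii).
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm1}]
We assume that no critical set with energy $L$ is degenerate stable, and prove (a). Let $\St$ consist of $\emptyset$, $M$ and all stable critical sets with energy less than $L$.

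By Theorem \ref{compact}, any sequence in $\St\setminus\{\emptyset,M\}$ has a subsequence which converges smoothly to a stable critical set. If the limit had energy $L$, it would be strictly stable by our assumption. It would then be isolated by the inverse function theorem, which is impossible as it differs from every term of the sequence. Therefore $\St$ is compact and $\sup_\St\A<L$. By Lemma \ref{interpol} there is $d>0$ such that
\begin{equation}\label{close}
S,S'\in\St\ \text{ and }\ |S\Delta S'|<d\quad\implies\quad S\sim S'.
\end{equation}
The rest of the argument consists of three steps.

\medskip

\textbf{Step 1:} We find barriers $S,S'\in\St$ and an unstable critical set $\Omega$ with $\A(\Omega)=L$ such that
\begin{equation}\label{between}
S\preceq\Omega\preceq S',\qquad S\not\sim S',
\end{equation}
and
\begin{equation}\label{consecutive}
T\in\St\ \text{ and }\ S\preceq T\preceq S'\quad\implies\quad T=S\ \text{ or }\ T=S'.
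\end{equation}

Let us call a pair $(S,S')\in\St\times\St$ a \emph{pass} if $S\preceq S'$ and $S\not\sim S'$. A \emph{route} is a finite sequence of passes $(S_i,S_i')$, $i=1,\dots,k$, such that
\[
\emptyset\sim S_1,\qquad S_i'\sim S_{i+1}\ \text{ for }i<k,\qquad S_k'\sim M .
\]
Its \emph{cost} is $\sum_i|S_i'\setminus S_i|^2$. By \eqref{start} the single pass $(\emptyset,M)$ is a route. Every pass costs at least $d^2$ by \eqref{close}, so $k$ is bounded along a sequence of routes which minimizes the cost. Since $\St$ is compact, $\preceq$ is closed and \eqref{close} holds, a subsequence converges to a route of least cost. We fix this route.

Each of its passes $(S,S')$ satisfies \eqref{consecutive}. Indeed, if $T\ne S,S'$, we replace $(S,S')$ by the pairs $(S,T)$ and $(T,S')$, discarding a pair whose members are equivalent. The result is a route, and its cost is smaller because $a^2+b^2<(a+b)^2$ for $a,b>0$.

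For each pass we fix an increasing path from $S_i$ to $S_i'$ in $\{\A\le L\}$. The finitely many equivalences in the route hold at a common level $\ell<L$. Given $\eps_j\to0$, we form $\eps_j$-chains from $\emptyset$ to $M$ which follow these paths across the passes and stay in $\{\A\le\ell\}$ in between. By Lemma \ref{interpol} we refine them to strong $\eps_j$-chains $\Phi_j$. Then $\max_{\Phi_j}\A\to L$, and every member of $\Phi_j$ either has energy at most $\ell+o(1)$ or lies within distance $\eps_j$ of one of the paths.

Let $\Omega$ be the critical set given by Theorem \ref{minmax}. As $\A(\Omega)=L>\ell$ and $\A$ is lower semicontinuous, $\Omega$ lies on the path of some pass $(S,S')$. This gives \eqref{between}. Note that $\Omega\ne S,S'$, since the energies differ. The path thus approaches $\Omega$ through proper subsets with energy at most $\A(\Omega)$, and by Lemma \ref{strict} the set $\Omega$ is not strictly stable. It is not degenerate stable by assumption, so it is unstable.

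\medskip

\textbf{Step 2:} We prove that for every set $F$ with $\A(F)<L$
\begin{align}
S\subset F\preceq\Omega\quad&\implies\quad F\sim S,\label{down}\\
\Omega\preceq F\subset S'\quad&\implies\quad F\sim S'.\label{up}
\end{align}

Let $F$ be as in \eqref{down} and choose $h>0$ so small that $\A(F)+C_1h^{\frac{n-1}{n}}<L$. We define a decreasing discrete flow by setting $F_0=F$ and letting $F_{k+1}$ be a minimizer of $\A$ in the class
\[
\{G\in[S,F_k]:\ |F_k\setminus G|\le h\}.
\]
The energies $\A(F_k)$ are non-increasing and the sets $F_k$ converge to $R=\bigcap_kF_k\supset S$. Thus $\A(R)\le\A(F_k)$ for all $k$. For large $k$, the sets $R,F_k,F_{k-1},\dots,F_0$ form an $h$-chain in $[R,F]\cap\{\A\le\A(F)\}$. Lemmas \ref{interpol} and \ref{nested} and the choice of $h$ give
\begin{equation}\label{limit}
R\sim F\qquad\text{and}\qquad R\preceq F\preceq\Omega .
\end{equation}
Moreover,
\begin{equation}\label{inward}
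\A(R)\le\A(G)\qquad\text{for all }G\in[S,R]\text{ with }|R\setminus G|<h,
\end{equation}
because such a set $G$ competes with $F_{k+1}$ when $k$ is large.

It remains to show that the flow reaches the barrier, i.e., $R=S$. Let $T$ be a minimizer of $\A$ in $[R,\Omega]$. If $G\in[S,\Omega]$ and $|G\Delta T|<h$, then $|R\setminus G|<h$, and by \eqref{submod} and \eqref{inward}
\[
\A(G)\ge\A(G\cup R)+\A(G\cap R)-\A(R)\ge\A(G\cup R)\ge\A(T).
\]
Hence Lemma \ref{obstacle} applies in $[S,\Omega]$. Since $\A(T)\le\A(R)<L$, we conclude that $T\in\St$.

By \eqref{between} and \eqref{limit} there are increasing paths $(E_t)$ from $S$ to $\Omega$ and $(G_t)$ from $R$ to $\Omega$ in $\{\A\le L\}$. The sets $E_t\cup T$ and $G_t\cap T$ belong to $[R,\Omega]$, so their energies are at least $\A(T)$. Then \eqref{submod} yields
\[
\A(E_t\cap T)\le\A(E_t)\le L\qquad\text{and}\qquad\A(G_t\cup T)\le\A(G_t)\le L .
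\]
The path $(E_t\cap T)$ goes from $S$ to $T$, and the path $(G_t\cup T)$ from $T$ to $\Omega$. Thus $S\preceq T\preceq\Omega\preceq S'$. Since $T\subset\Omega\subsetneq S'$, property \eqref{consecutive} gives $T=S$. As $S\subset R\subset T$, we obtain $R=S$, and \eqref{down} follows from \eqref{limit}.

The proof of \eqref{up} is the same, with the inclusions reversed and with unions and intersections interchanged. The discrete flow then increases to a set $R\subset S'$, the set $T$ is a minimizer in $[\Omega,R]$, and Lemma \ref{obstacle} is applied in $[\Omega,S']$.

\medskip

\textbf{Step 3:} We show that $\Omega$ has no touching points and that its index is one.

Let $\psi\ge0$ be any smooth function on $\Sigma$ which vanishes on the stable components and satisfies $Q(\psi)<0$. An unstable component is common with neither $S$ nor $S'$. By Remark \ref{common} and \eqref{secondvar}, for small $t_0>0$ we have
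\begin{equation}\label{variation}
S\subset\Omega_{t\psi}\subset S'\quad\text{and}\quad\A(\Omega_{t\psi})<L\qquad\text{for }0<|t|\le t_0 .
\end{equation}
The sets $\Omega_{t\psi}$ form an increasing path, so $\Omega_{-t_0\psi}\preceq\Omega\preceq\Omega_{t_0\psi}$. By Step 2 we have $\Omega_{-t_0\psi}\sim S$ and $\Omega_{t_0\psi}\sim S'$. Therefore, by \eqref{between},
\begin{equation}\label{separated}
\Omega_{-t_0\psi}\not\sim\Omega_{t_0\psi}\qquad\text{for all small }t_0>0 .
\end{equation}

Suppose now that $p$ is a touching point. Let $\varphi>0$ be the first eigenfunction of an unstable component, extended by zero. Since $\dim\Sigma\ge2$, points have zero capacity in $\Sigma$. Multiplying $\varphi$ by a logarithmic cut-off, we thus obtain a function $\psi$ as above which vanishes near both preimages of $p$. For small $t_0$, all the sets $\Omega_{t\psi}$ with $|t|\le t_0$ agree with $\Omega$ in a fixed neighborhood of $p$.

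In this neighborhood we insert the neck, as in \cite[Section 4, Step 1]{JN}. Choose the coordinates in Definition \ref{critdef} so that the metric is Euclidean at $p$ and $\nabla u_1(0)=\nabla u_2(0)=0$, and set
\[
Z_s=\{x:\ |x'|<s,\ u_1(x')\le x_n\le u_2(x')\}.
\]
Adding $Z_s$ to $\Omega$ increases the volume and removes two discs of radius $s$ from the boundary. It creates a lateral surface of area at most $Cs^n$, because $u_2-u_1\le C|x'|^2$. Hence, for small $s_0$,
\[
e(s):=\A(\Omega\cup Z_s)-\A(\Omega)\le-C^{-1}s^{n-1}+Cs^n<0\qquad\text{for }0<s\le s_0 .
\]
The two deformations take place in disjoint regions, and so
\[
\A(\Omega_{t\psi}\cup Z_s)=\A(\Omega_{t\psi})+e(s)\qquad\text{for }|t|\le t_0,\ \ 0\le s\le s_0 .
\]
We let $(t,s)$ run along the three segments
\[
(-t_0,0)\to(-t_0,s_0)\to(t_0,s_0)\to(t_0,0).
\]
This gives a continuous family of sets from $\Omega_{-t_0\psi}$ to $\Omega_{t_0\psi}$. By \eqref{variation}, the energy along it is at most
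\[
\max\{\A(\Omega_{-t_0\psi}),\ L+e(s_0),\ \A(\Omega_{t_0\psi})\}<L,
\]
which contradicts \eqref{separated}. Thus $\pa\Omega$ is embedded.

Finally, suppose that the index is at least two. Then there are two functions $\psi$ and $\tilde\psi$ as at the beginning of this step which have disjoint supports. If two components are unstable, we take their first eigenfunctions. Otherwise we truncate and mollify the positive and negative parts of a second eigenfunction of the unstable component. The sets $\Omega_{t\psi+s\tilde\psi}$, along the same three segments, again contradict \eqref{separated}. Since $\Omega$ is unstable, its index is one.
\end{proof}

\begin{thebibliography}{KMN}

\bibitem[BWi]{BWi} C. Bellettini and N. Wickramasekera, \emph{The inhomogeneous Allen--Cahn equation and the existence of prescribed-mean-curvature hypersurfaces}, arXiv:2010.05847.

\bibitem[BWo]{BWo} C. Bellettini and M. Workman, \emph{Embeddedness of min-max CMC hypersurfaces in manifolds with positive Ricci curvature}, NoDEA Nonlinear Differential Equations Appl. \textbf{31} (2024).

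\bibitem[BS]{BS} D. Bienstock and P. Seymour, \emph{Monotonicity in graph searching}, J. Algorithms \textbf{12} (1991), 239--245.

\bibitem[CL]{CL} G. R. Chambers and Y. Liokumovich, \emph{Existence of minimal hypersurfaces in complete manifolds of finite volume}, Invent. Math. \textbf{219} (2020), 179--217.

\bibitem[CLS]{CLS} O. Chodosh, Y. Liokumovich and L. Spolaor, \emph{Singular behavior and generic regularity of min-max minimal hypersurfaces}, Ars Inven. Anal. (2022).

\bibitem[FJM]{FJM} N. Fusco, V. Julin and M. Morini, \emph{Stationary sets and asymptotic behavior of the mean curvature flow with forcing in the plane}, J. Geom. Anal. \textbf{32} (2022).

\bibitem[JN]{JN} V. Julin and J. Niinikoski, \emph{Stationary sets of the mean curvature flow with a forcing term}, arXiv:2011.13666.

\bibitem[KMN]{KMN} D. Ketover, F. C. Marques and A. Neves, \emph{The catenoid estimate and its geometric applications}, J. Differential Geom. \textbf{115} (2020), 1--26.

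\bibitem[Ma]{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem[MR]{MR} L. Mazet and H. Rosenberg, \emph{Minimal hypersurfaces of least area}, J. Differential Geom. \textbf{106} (2017), 283--316.

\bibitem[PX]{PX} F. Pacard and X. Xu, \emph{Constant mean curvature spheres in Riemannian manifolds}, Manuscripta Math. \textbf{128} (2009), 275--295.

\bibitem[Pi]{Pi} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem[SS]{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

\bibitem[So]{So} A. Song, \emph{Embeddedness of least area minimal hypersurfaces}, J. Differential Geom. \textbf{110} (2018), 345--377.

\bibitem[Ta]{Ta} I. Tamanini, \emph{Boundaries of Caccioppoli sets with H\"older-continuous normal vector}, J. Reine Angew. Math. \textbf{334} (1982), 27--39.

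\bibitem[Wh]{Wh} B. White, \emph{Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents}, arXiv:1901.05148.

\bibitem[Ye]{Ye} R. Ye, \emph{Foliation by constant mean curvature spheres}, Pacific J. Math. \textbf{147} (1991), 381--396.

\bibitem[Zh]{Zh} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. \textbf{192} (2020), 767--820.

\bibitem[ZZ1]{ZZ1} X. Zhou and J. J. Zhu, \emph{Min-max theory for constant mean curvature hypersurfaces}, Invent. Math. \textbf{218} (2019), 441--490.

\bibitem[ZZ2]{ZZ2} X. Zhou and J. J. Zhu, \emph{Existence of hypersurfaces with prescribed mean curvature I -- generic min-max}, Camb. J. Math. \textbf{8} (2020), 311--362.

\end{thebibliography}

\end{document}
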